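\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,titlesec,amsthm,hyperref}
\titleformat{\section}{\large\bfseries}{\thesection.}{1em}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}

\title{The Degree of Regularity of a Single Linear Homogeneous Equation Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An equation is called {\it $r$-regular} when no $r$-coloring of the positive integers avoids monochromatic solutions to it. In 1933, Rado characterized the linear homogeneous equations that are $2$-regular, and those that are $r$-regular for all $r$. We show that for each sufficiently large fixed $r$ there is no such characterization: no algorithm decides whether a single linear homogeneous equation is $r$-regular. In fact, every recursively enumerable set occurs as the set of $k$ for which an equation $(a_1+a_0/k)x_1+a_2x_2+\cdots+a_{n-1}x_{n-1}=a_nx_n$ is $r$-regular, where $n=O(r)$. We deduce that $r$-color Rado numbers have no computable bound, and that the degree of regularity of an equation over the positive integers can be unprovable in ZFC.
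\end{abstract}

\section{Introduction}
\label{sec:intro}
In 1933, Rado \cite{rado} determined which equations
\begin{equation}
\label{eq:general}
a_1x_1+\cdots+a_nx_n=0,
\end{equation}
with nonzero rational coefficients, have a monochromatic solution in every finite coloring of $\N=\{1,2,\ldots\}$. They are the equations in which some of the coefficients add up to zero, and they are called {\it regular}. He also began the study of a fixed number of colors. Equation (\ref{eq:general}) is {\it $r$-regular} if it has a monochromatic solution in every $r$-coloring of $\N$. For an equation that is not regular, the greatest such $r$ is its {\it degree of regularity}.

Rado showed that an equation in at least three variables is $2$-regular exactly when it has coefficients of both signs. No characterization is known for any $r\geq 3$ (see \cite{cdw}). Finding the number of colors needed to avoid an equation is one of the basic questions listed by Alexeev, Fox, and Graham \cite{afg}, and it has been answered for special families. Alexeev and Tsimerman \cite{at} proved that every degree of regularity occurs. Golowich \cite{golowich} found the degree of regularity of $x_1+2x_2+\cdots+2^{n-2}x_{n-1}=2^{n-1}x_n$, confirming a conjecture of Fox and Radoi\v ci\'c \cite{fr}. Fox and Kleitman \cite{fk} proved that $24$-regular equations in three variables are regular. Chang, De Loera, and Wesley \cite{cdw} computed the degree of regularity of $ax+by=cz$ for $1\le a,b,c\leq 5$, and disproved a conjecture of \cite{golowich} on equations in many variables.

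We prove that the general problem is unsolvable. When just one coefficient varies, $r$-regularity can already follow any recursively enumerable pattern.

\begin{theorem}
\label{thm:main}
There is an absolute constant $r_0$ such that for each $r\geq r_0$ there is an integer $n=O(r)$ with the following property. For every recursively enumerable set $K\subseteq\N$, there are positive integers $a_0,\ldots,a_n$ such that, for all $k\in\N$, the equation
\begin{equation}
\label{eq:main}
\left(a_1+\frac{a_0}{k}\right)x_1+a_2x_2+\cdots+a_{n-1}x_{n-1}-a_nx_n=0
\end{equation}
is $r$-regular if and only if $k\in K$. For every $k$, this equation is $(r-1)$-regular and is not regular.
\end{theorem}

By compactness, an $r$-regular equation can be recognized by checking all colorings of a long enough finite interval. Hence the sets of parameters that arise from families (\ref{eq:main}) are exactly the recursively enumerable sets. Taking $K$ to be the halting set gives the following.

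\begin{corollary}
\label{cor:main}
For each fixed $r\geq r_0$, it is undecidable whether a single linear homogeneous equation is $r$-regular, even for a fixed number of variables. In particular, the degree of regularity is not computable.
\end{corollary}

The closest earlier result that we know of is due to Farhangi, Jackson, and Mance \cite{fjm}, who reduced versions of Hilbert's tenth problem to the partition regularity of polynomial equations. There the difficulty is already present in the solution set. The solution set of (\ref{eq:general}) is a hyperplane, so in our case the computation has to be carried by the coloring.

Our strategy starts from the colorings $\lfloor\log_\lambda x\rfloor \bmod r$, a standard source of upper bounds \cite{fk,cdw}. We design an equation for which any $r$-coloring without monochromatic solutions gives rise to a coloring of the positive reals by intervals. Many equal coefficients allow us to pass to the reals, and a second group of coefficients forces each color into a fixed template. Some endpoints of the intervals remain free to move. The remaining coefficients impose linear inequalities on these endpoints, which make them trace out an infinite computation.

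Section \ref{sec:lemmas} contains the lemmas on passing to the reals and on encoding computations. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Section \ref{sec:ext} gives further consequences.

\section{Lemmas}
\label{sec:lemmas}
We write $\Q_+$ and $\R_+$ for the positive rationals and reals, $aA$ for $\{ax:x\in A\}$, and $\overline A$ for the closure of $A$ in $\R_+$. Throughout,
\[ N=20r \qquad\text{and}\qquad \lambda=3/2. \]
Every finite subset of $\Q_+$ has a dilate in $\N$. So, by compactness, an equation that is not $r$-regular is avoided by some $r$-coloring of $\Q_+$.

Our first lemma is a variant of the known fact that iterated sumsets of dense sets contain long progressions (see Lev \cite{lev}). We use Kneser's theorem \cite[Chapter 4]{nathanson}: if $X$ is a nonempty subset of a finite abelian group and $H$ is the stabilizer of its $h$-fold sumset, then that sumset has at least $h|X+H|-(h-1)|H|$ elements.

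\begin{lemma}
\label{lem:sums}
Let $\Q_+$ be $r$-colored, and let $I\subset\R_+$ be a bounded open interval. There are a color class $A$ and an open interval $J$ of length $4|I|$ such that every rational in $J$ is a sum of $N$ elements of $A\cap I$.
\end{lemma}

\begin{proof}
Let $Q=j!$ and $M=|QI\cap\Z|$. Some class $A$ has the property that $B=Q(A\cap I)\cap\Z$ has at least $M/r$ elements for infinitely many $j$. Fix $y\in A\cap I$, and take such a $j$ large. Put $B'=B-\min B$ and $g=\max B'$, so that $M>g\geq |B|-1\geq M/(2r)$.

The image $X$ of $B'$ in $\Z/g\Z$ contains $0$ and has at least $g/(2r)$ elements. Let $H=d\Z/g\Z$, with $d\mid g$, be the stabilizer of its $4r$-fold sumset. If $X\not\subseteq H$, then $|X+H|\geq2|H|$, and Kneser's theorem gives this sumset more than $2r|X|\geq g$ elements. So $X\subseteq H$, the sumset equals $H$, and $d\leq 2r$.

Choose a multiple $N'$ of $d$ with $18r<N'\leq 20r$. Using $4r$ summands to fix the residue modulo $g$, and taking the others from $\{0,g\}$, we can write every multiple of $d$ in $[4rg,(N'-4r)g]$ as a sum of $N'$ elements of $B'$. This interval has length at least $5M$. Now add $N'\min B+(N-N')Qy$, which is a multiple of $d$ when $j$ is large, and divide by $Q$. We obtain an interval $J_j\subseteq NI$ of length at least $(5-o(1))|I|$ in which every multiple of $d/Q$ is a sum of $N$ elements of $A\cap I$. Infinitely many $J_j$ contain a common open interval $J$ of length $4|I|$, and any given rational is a multiple of $d/Q$ for all large $j$.
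\end{proof}

\begin{definition}
For $A\subseteq\Q_+$, let $U(A)$ be the largest open subset of $\R_+$ whose rational points are all sums of $N$ elements of $A$. Let $C(A)=\overline A\cap \frac1N\overline{U(A)}$.
\end{definition}

Applying Lemma \ref{lem:sums} to intervals shrinking to a point, we see that for any $r$-coloring $A_1,\ldots,A_r$ of $\Q_+$,
\begin{equation}
\label{eq:cover}
C(A_1)\cup\cdots\cup C(A_r)=\R_+.
\end{equation}
The next lemma lets us discard terms of an equation. In this respect it plays the role of \cite[Theorem 4.1]{golowich}.

\begin{lemma}
\label{lem:real}
Let $a_1,\ldots,a_q,b\in\Q_+$, and suppose $A\subseteq\Q_+$ contains no solution to
\[ x_0=a_1x_1+\cdots+a_qx_q+b(x_{q+1}+\cdots+x_{q+N}). \]
Write $U=U(A)$ and $C=C(A)$, and suppose $\inf C=0$. Then the following hold for every $I\subseteq\{1,\ldots,q\}$.
\begin{enumerate}
\item[(a)] The set $\sum_{i\in I}a_i\overline A+bU$ is disjoint from $\overline A$.
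\item[(b)] The sets $\sum_{i\in I}a_iC$ and $\sum_{i\in I}a_iC+NbC$ are disjoint from the interior of $C$.
\item[(c)] If positive numbers satisfy $\xi_0=\sum_{i\in I}a_i\xi_i$, then the set $Y$ of $x$ with $\xi_ix\in C$ for all $i\in I\cup\{0\}$ has Lebesgue measure zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Omega=\sum_{i=1}^qa_iA+bU$ is open. Each of its rational points is a value of the right side of the equation on $A$, so $\Omega$ is disjoint from $A$, and hence from $\overline A$. The set in (a) lies in $\Omega$: approximate the elements of $\overline A$ by elements of $A$, give the unused variables very small values in $A$, and absorb the error in the open set $U$.

Part (b) follows, because $0$ and all points of $NC$ are limits of points of $U$. For (c), part (a) shows that $\xi_0Y+bu$ is disjoint from $\xi_0Y$ for all $u\in U$. But a set of positive measure meets all of its sufficiently small translates.
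\end{proof}

We turn to computations. They will have no distinguished starting time, so we need a machine that does the right thing from every configuration. The recursion below adapts an idea of Hooper \cite{hooper}, and the passage to piecewise affine maps follows \cite{moore,bbkpt}. We give a proof because we need the input to enter as the parameter $1/k$.

\begin{lemma}
\label{lem:machine}
There are an integer $d$ and a finite union $\mathcal R\subseteq[0,1]^{2d+2}$ of closed rational polytopes with the following property. For every recursively enumerable $K\subseteq\N$ there is $e\in\N$ such that $k\notin K$ if and only if some sequence $z:\Z\to[0,1]^d$ satisfies
\[ (z(t),z(t+1),1/k,1/e)\in\mathcal R\qquad\text{for all }t\in\Z. \]
\end{lemma}

\begin{proof}
There is a deterministic counter machine $M$ that is universal in the following sense \cite{minsky}. For each such $K$ there is $e\in\N$ such that $M$, started with $k$ and $e$ in its first two counters and zero in the others, halts exactly when $k\in K$.

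We describe a machine with finitely many infinite binary stacks. The {\it value} of a stack is the number of consecutive ones at its top, possibly $\infty$. There is a stack for each counter of $M$, a history stack, a stack of return addresses, and two more stacks $A_0,A_1$. We use four subroutines.

{\sc Open} pushes $0$ on every counter stack, pushes $k$ ones on the first and $e$ ones on the second, and pushes a record of the initial state of $M$ on the history stack. {\sc Forward} performs one step of $M$, reading the state from the top record and using the values of the stacks as counters. It pushes a record of this step, and crashes if $M$ has now halted. {\sc Back} pops a record and undoes the step recorded in it. {\sc Close} pops as many symbols from each stack as {\sc Open} pushes. Records have a fixed length, and a meaningless record causes a crash.

For $i=0,1$, the procedure $\Pi_i$ is as follows.
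\begin{enumerate}
\item Push $0$ on $A_{1-i}$, and run {\sc Open}.
\item While the top of $A_i$ is $1$: pop it, call $\Pi_{1-i}$, push $1$ on $A_{1-i}$, and run {\sc Forward}.
\item While the top of $A_{1-i}$ is $1$: pop it, call $\Pi_{1-i}$, push $1$ on $A_i$, and run {\sc Back}.
\item Run {\sc Close}, pop $A_{1-i}$, and return.
\end{enumerate}
A call pushes one bit on the address stack. A return from $\Pi_i$ pops one bit, and accordingly resumes $\Pi_{1-i}$ just after the call in line 2 or in line 3.

The {\it argument} of a call to $\Pi_i$ is the value of $A_i$ on entry. By induction on $s$, a call with finite argument $s$ crashes if $M$ halts within $s$ steps. Otherwise it makes calls with arguments $0,1,\ldots,s-1,s-1,\ldots,1,0$, and returns with all stacks restored. Likewise, a call with argument $\infty$ crashes if $M$ halts, and runs forever if it does not. So there is an infinite execution when $k\notin K$.

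Suppose now that $M$ halts, and that there is an infinite execution from some configuration. The calls made during it have bounded arguments, and all return with the stacks restored. Consider the procedure in which the execution starts. Its loop in line 2 ends, since the arguments of its calls increase. Its loop in line 3 ends, since the arguments are finite and decrease. So it returns, and the same reasoning applies to the procedure that resumes, and so on forever.

At the $j$th of these outer returns, say from $\Pi_i$, let $s_j$ be the value of $A_i$. The procedure $\Pi_{1-i}$ that resumes performs at least $s_j$ complete iterations of line 3, and in line 3 it pushes at least $s_j+1$ ones on $A_{1-i}$. Thus $s_{j+1}\geq s_j+1$, and if $s_j\geq1$ a call is made with argument at least $s_j-1$. This contradicts the boundedness of the arguments.

Finally we encode the machine. Represent its control state by a rational coordinate, and a stack $\sigma_1\sigma_2\cdots$ by $\sum_j2\sigma_j3^{-j}$. Popping $\sigma$ is the relation $z'=3z-2\sigma$ on $[0,1]^2$, and pushing is its inverse. A number outside the Cantor set acts as a finite stack that cannot be read past its end. Padding such a stack arbitrarily does not change an infinite execution. To repeat an action $k$ times, set a further coordinate $\tau\in[0,1]$ to $0$. Then repeatedly either perform the action and add $1/k$ to $\tau$, or exit if $\tau=1$. From any configuration this loop ends or gets stuck, as the argument above requires. The same works for $e$.

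One step of the machine is now a finite union $\mathcal R$ of closed rational polytopes. By compactness, it has a one-sided infinite orbit if and only if it has a two-sided one.
\end{proof}

We next put $\mathcal R$ into the form that an equation can express.

\begin{definition}
\label{def:system}
A {\bf system} consists of a finite set $V$, a subset $V_0$ divided into pairs $\{v,\bar v\}$, an element $v_*\in V_0$, and a finite list of conditions on numbers $y_v(t)\in[1,\lambda]$, for $v\in V$. Each condition is imposed for all $t\in\Z$, and has one of these types:
\begin{enumerate}
\item[(B)] $y_v(t)\in\{1,\lambda\}$;
\item[(C)] $y_u(t)\leq\kappa y_v(t+s)$, or $y_u(t)\leq\kappa$, or $\lambda\leq\kappa y_v(t)$, where $s\in\{-1,0,1\}$ and $\kappa\in[1,\lambda]$ is rational;
\item[(M)] $y_u(t)\leq\frac12(y_v(t)+y_{v'}(t))$, where $v,v'\in V_0$.
\end{enumerate}
No $u$ may occur on the left of two conditions of type (M). For each $v\in V_0$, the conditions of type (C) must include the bounds $\frac98\leq y_v(t)\leq\frac{11}8$, and the whole list must imply $y_v(t)+y_{\bar v}(t)\geq\frac52$.

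A {\bf $\theta$-run} is a solution of the conditions in which, for all $t$ and all $v\in V_0$,
\[ y_v(t)+y_{\bar v}(t)=\tfrac52\qquad\text{and}\qquad y_{v_*}(t)=\theta. \]
\end{definition}

\begin{corollary}
\label{cor:system}
For every recursively enumerable $K\subseteq\N$ there is a system that has a $(\frac98+\frac1{4k})$-run if and only if $k\notin K$. Only the constants $\kappa$ in the system depend on $K$.
\end{corollary}

\begin{proof}
Take variables in $[0,1]$ for the coordinates of $\mathcal R$ and for the constants $0$ and $1$. Let $v_*$ be the variable that is to equal $1/k$. For each polytope of $\mathcal R$, add a variable $\beta\in\{0,1\}$, and replace each of its defining inequalities $f\leq0$ by $f\leq c(1-\beta)$ with $c$ a large integer. Require the sum of the $\beta$'s to be at least $1$.

After clearing denominators, each inequality compares two sums of variables, with repetitions. Pad both sums with zeros to the same length, a power of two, and compute their averages by adding variables for successive midpoints. Every condition now has one of the forms
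\[ z_v\in\{0,1\},\qquad z_v=\text{constant},\qquad z_u(t)\leq z_v(t+s),\qquad z_u=\tfrac12(z_v+z_{v'}). \]
Give each variable a partner $z_{\bar v}=1-z_v$, let $V_0$ consist of all variables so far, and substitute $y=\frac98+\frac z4$. The partner relations and the value of $v_*$ become the two equalities in the definition of a run. The other constants, the comparisons, and the bounds are of type (C).

Given the partner relations, a midpoint equation is equivalent to the two inequalities $y_u\leq\frac12(y_v+y_{v'})$ and $y_{\bar u}\leq\frac12(y_{\bar v}+y_{\bar v'})$. We also add the inequalities $\frac54\leq\frac12(y_v+y_{\bar v})$. Inserting a new variable between the two sides of each of these inequalities gives conditions of types (C) and (M), the latter with distinct left sides. Lastly, $y_v\in\{\frac98,\frac{11}8\}$ is expressed using a new variable $y_u\in\{1,\lambda\}$ with $y_v\leq\frac98y_u$ and $y_u\leq\frac{12}{11}y_v$.
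\end{proof}

\section{Proof of Main Theorem}
\label{sec:main}
Fix the system of Corollary \ref{cor:system} and a rational $\theta\in[\frac98,\frac{11}8]$. We construct an equation $\E_\theta$ that fails to be $r$-regular exactly when there is a $\theta$-run. The construction uses an integer $\ell$, which is large in terms of the number of variables and conditions of the system. We then take $r$ large in terms of $\ell$. Neither requirement depends on $K$ or $\theta$.

\paragraph{The template.}
Name the first $3|V|+7$ terms of the sequence $3\ell,6\ell,12\ell,\ldots$, in increasing order,
\begin{equation}
\label{eq:numbers}
z_0,\ z_1,\ z_2,\qquad h_{v,i}\ \ (v\in V,\ i=0,1,2),\qquad g_0,\ g_1,\ g_2,\ D.
\end{equation}
Put $h_{v,3}=h_{v,0}$, $m=100D$, and $P=rm$. Note that $m$ is a fixed multiple of $\ell$. The {\it template} $\Lambda\subset\Z$ consists of three {\it blocks} and some {\it outer points}.
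\begin{itemize}
\item For $i=0,1,2$, block $i$ contains $im+g_i$ and, for each $v\in V$, the {\it pair}
\[ L_{v,i}=im+h_{v,i},\qquad R_{v,i}=im+h_{v,i+1}. \]
Block $0$ also contains $z_0,z_1,z_2,D$.
\item For each integer $\rho\in[0,m)$ not listed in (\ref{eq:numbers}), there is an outer point $\rho+100m\cdot4^\rho$.
\end{itemize}
We abbreviate $L_v=L_{v,0}$ and $R_v=R_{v,0}$. Let $W=\max\Lambda-\min\Lambda$. It does not depend on $r$, so we may assume $r>W$, and in particular $P>100W$.

The elements of $\Lambda+P\Z$ are called {\it sites}. A site is {\it solid} unless it is congruent modulo $P$ to a member of a pair. The least element $z_0$ and the greatest element of $\Lambda$ are solid. Modulo $m$, each residue $h_{v,i}$ is represented in $\Lambda$ by one $L$ and one $R$, and each other residue by one solid site. Thus $\Lambda$ has $3|V|$ pairs and $m-3|V|$ solid sites. Define
\begin{gather*}
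O=\{im+j: i,j\in\Z,\ |i|\leq2,\ |j|\leq D\},\qquad \Delta=(\Lambda-\Lambda)\cup O\subseteq[-W,W],\\
F=\{j\in\Z: |j|\leq 2P,\ [j,j+\ell]\cap(\Delta+P\Z)=\emptyset\}.
\end{gather*}
In particular, $F$ contains every integer strictly between $W$ and $P-W-\ell$.

\paragraph{The equation.}
The equation $\E_\theta$ has the form $x_0=\sum_i a_ix_i$. Each coefficient is given as $\kappa\lambda^j$, with a {\it weight} $\kappa$ and an integer {\it exponent} $j$. There is one coefficient $\lambda^j$ for each $j\in F$, and there are $N$ further coefficients equal to $b=\lambda^{W+1}$. All of these have weight $1$ and exponent in $F$. The remaining coefficients are called {\it links}. A link has a target site $p$ and a source site $p'$, and its exponent is $p-p'$. The links are as follows.
\begin{center}
\begin{tabular}{l|c|c|c}
Purpose & Target & Source & Weight\\ \hline
each pair & $L_{v,i}$ & $R_{v,i}$ & $1$\\
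(B) $y_v\in\{1,\lambda\}$ & $L_v$ & $R_v$ & $3/4$\\
(C) $y_u(t)\leq\kappa y_v(t+s)$ & $L_u$ & $R_v+sP$ & $\kappa$\\
(C) $y_u\leq\kappa$ & $L_u$ & $z_0$ & $\kappa$\\
(C) $\lambda\leq\kappa y_v$ & $z_0$ & $R_v$ & $\kappa$\\
parameter & $L_{v_*}$ & $z_0$ & $\theta$\\
(M) $y_u\leq\frac12(y_v+y_{v'})$, two links & $L_u$ & $R_v$ and $R_{v'}$ & $1/2$\\
orientation, two links & $z_1$ and $z_2$ & $z_0$ & $1/2$\\
balance, for each $v\in V_0$ & $D$ & $L_v$ & $w_v$
\end{tabular}
\end{center}
The weights $w_v$ are chosen after the next lemma, which concerns only the exponents. For $j\in\Z$, let $\delta(j)$ be the least difference of two sites that exceeds $j$, and let $q(j)$ be the greatest site less than $D-j$.

\begin{lemma}
\label{lem:exponents}
\begin{enumerate}
\item[(a)] Let a link have target $p$ and source $p'$. If two sites $s,s'$ satisfy $|(s-s')-(p-p')|<3\ell$, then $(s,s')=(p+tP,p'+tP)$ for some $t\in\Z$.
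\item[(b)] The sum of $\lambda^{2+j-\delta(j)}$ over the exponents $j$ of all coefficients is at most $1/10$.
\item[(c)] If $j$ is the exponent of any coefficient other than a balance link, then $q(j)$ is solid.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After reducing modulo $P$, we may assume that all four sites lie in $\Lambda$. Since $3\ell\leq|p-p'|\leq D$, we have $0<|s-s'|<2D$, so $s$ and $s'$ lie in one block. Both differences are then multiples of $3\ell$, so they are equal. A nonzero difference of two powers of two determines both powers. Finally, the two numbers from (\ref{eq:numbers}) used by any link occur together in only one block, because $h_{v,i}$ occurs only in blocks $i$ and $i-1 \bmod 3$.

(b) For $j\in F$ we have $\delta(j)-j>\ell$, and $\delta$ takes at most $5|\Lambda|^2\leq20m^2$ values on $F$. Summing a geometric series for each value bounds the contribution of $F$ by $60m^2\lambda^{1-\ell}$. By (a), each link contributes at most $\lambda^{2-3\ell}$. These contributions tend to zero as $\ell$ grows. The $N$ copies of $b$ contribute $20r\lambda^{3+2W-P}$, which tends to zero as $r$ grows.

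(c) Suppose $q(j)$ is not solid, and lies in block $i$ shifted by $tP$. As $tP+im+g_i$ is a greater site, we have $tP+im<D-j\leq tP+im+g_i$. Hence $j\in O+P\Z$, so $j\notin F$. If instead $j$ is the exponent of a link other than a balance link, then $j$ is within $g_0=D/8$ of a multiple of $P$. So $q(j)$ is congruent to $g_0$ or $D$ modulo $P$, and is solid.
\end{proof}

Summing over all coefficients $a=\kappa\lambda^j$ other than the balance links, write
\[ \sum a\lambda^{q(j)+1-D}=\gamma_0+\gamma_1\theta, \]
where $\gamma_1\theta$ is the term of the parameter link. The numbers $\gamma_0,\gamma_1$ are positive rationals independent of $\theta$. Since $\kappa\leq\lambda$ and $D-q(j)\geq\delta(j)$, the sum is at most $1/10$. Define $w$ by
\[ \tfrac54w|V_0|+\tfrac52\gamma_1+\gamma_0=1, \]
so that $\frac35\leq w|V_0|\leq\frac45$. Put $w_{\bar v_*}=w+\gamma_1$, and $w_v=w$ for all other $v\in V_0$. This completes the definition of $\E_\theta$. All weights lie in $[1/(2|V|),\lambda]$, and only one coefficient depends on $\theta$. The weights were chosen to give the identity
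\begin{equation}
\label{eq:balance}
\begin{split}
\Sigma(t)&:=\sum_{v\in V_0}w_vy_v(t)+\gamma_0+\gamma_1\theta\\
&\phantom{:}=1+w\sum_{v\in V_0}\left(y_v(t)-\tfrac54\right)+\gamma_1\left(y_{\bar v_*}(t)+\theta-\tfrac52\right).
\end{split}
\end{equation}

\paragraph{From a run to a coloring.}

\begin{lemma}
\label{lem:upper}
If there is a $\theta$-run, then some $r$-coloring of $\R_+$ by intervals has no monochromatic solution to $\E_\theta$.
\end{lemma}

\begin{proof}
For $c\in\Z$ write $y_v[c]=y_v(\lfloor c/r\rfloor)$. For each $c\in\Z$ and $p\in\Lambda$, give the color $c \bmod r$ to the interval $\lambda^{cm+p}I$, where
\[ I=\begin{cases}[1,\lambda)&\text{if $p$ is solid},\\ [1,y_v[c+i])&\text{if }p=L_{v,i},\\ [y_v[c+i],\lambda)&\text{if }p=R_{v,i}.\end{cases} \]
These intervals partition $\R_+$. Indeed, if $j=cm+h_{v,i}$, then $\lambda^j[1,\lambda)$ receives one piece of type $L$ and one of type $R$, both cut at $\lambda^jy_v[c]$. For every other $j$ it receives one solid piece.

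Take the class of a color $c\in\{0,\ldots,r-1\}$, and divide it by $\lambda^{cm}$. It now consists of one piece, possibly empty, inside $\lambda^p[1,\lambda)$ for each site $p$. The two pieces of any pair have the same cut value, and at $L_v+tP$ and $R_v+tP$ this value is $y_v(t)$. Suppose this set contains a solution $x_0=\sum a_ix_i$, with $x_0$ at the site $p$ and $x_i$ at the site $p_i$. Let $j_i$ be the exponent of $a_i$. Every term satisfies $a_ix_i<x_0<\lambda^{p+1}$.

We cannot have $p-p_i<j_i$. For $j_i\in F$ this would give $a_ix_i\geq\lambda^{p+1}$. For a link, Lemma \ref{lem:exponents}(a) would give $a_ix_i\geq\lambda^{p+3\ell}/(2|V|)\geq\lambda^{p+1}$. Call the $i$th term {\it minor} if $p-p_i>j_i$, and {\it major} if $p-p_i=j_i$. A minor term is less than $\lambda^p\lambda^{2+j_i-\delta(j_i)}$, so the minor terms add up to at most $\lambda^p/10$. A major term comes from a link, and $p,p_i$ are its target and source, shifted by a common multiple of $P$.

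A link of type (B) cannot give a major term, since one of its two pieces is empty. Neither can a pair link, a link of type (C), or the parameter link, since the term would be at least the right endpoint of the piece containing $x_0$.

Suppose first that $p\not\equiv D\pmod P$. Then there are at most two major terms, each of weight $1/2$. If there is at most one, then $x_0<(\frac34+\frac1{10})\lambda^p<\lambda^p$, which is false. If there are two, they come from one condition of type (M), with $p=L_u+tP$. Their sum is at least $\frac12(y_v(t)+y_{v'}(t))\lambda^p\geq y_u(t)\lambda^p>x_0$, which is also false.

Now suppose $p=D+tP$. The variable of the balance link of $v$ lies at a site no greater than $L_v+tP$, so its term is less than $w_vy_v(t)\lambda^p$. All other terms are minor, so they have $p_i\leq q(j_i)+tP$ and add up to less than $(\gamma_0+\gamma_1\theta)\lambda^p$. Thus $x_0<\Sigma(t)\lambda^p$. But $\Sigma(t)=1$ by (\ref{eq:balance}), a contradiction.
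\end{proof}

\paragraph{From a coloring to the template.}
Call $X\subseteq\Z$ {\it free} if no difference of two of its elements lies in $F$ or equals some $L_{v,i}-R_{v,i}$, and $X$ contains no translate of $\{-z_0,-z_1,-z_2\}$. Call $X$ {\it perfect} if some translate of it consists of all solid sites together with exactly one of $L_{v,i}+tP$ and $R_{v,i}+tP$ for each $v,i,t$.

\begin{lemma}
\label{lem:free}
Let $X$ be a random free set whose distribution is invariant under translations. Then $\Pr(0\in X)\leq1/r$, and if equality holds then $X$ is almost surely perfect.
\end{lemma}

\begin{proof}
Divide $\Lambda$ into parts $\Lambda_\nu$. One part is the union of the three blocks, and for it we put $b_\nu=0$. Each outer point $\rho+100m\cdot4^\rho$ is a part by itself, with $b_\nu=100m\cdot4^\rho$. Thus $\Lambda_\nu\subseteq[b_\nu,b_\nu+3m)$. By uniqueness of base $4$ expansions, two sums of three $b_\nu$'s differ by at least $100m$ unless they have the same summands.

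Consequently $\Delta$ is a union of widely separated sets, namely $O$ and the sets $\Lambda_\nu-\Lambda_\mu$ with $\nu\neq\mu$. All points of the blocks are multiples of $3\ell$, so consecutive elements of $\Delta+P\Z$ differ either by $1$ or by at least $3\ell$. Hence every $j\notin\Delta+P\Z$ with $|j|\leq2P$ lies in $F\cup(-F)$. A free set therefore splits into {\it groups} $G$ with $G-G\subseteq\Delta$, and distinct groups are at distance at least $P-W$.

We claim that a group $G$ with $|G|\geq m$ lies in a translate of $\Lambda$ or of $-\Lambda$. Let $\mathbf e_\nu$ be independent vectors. For $j\in\Delta$, put $\pi(j)=0$ if $j\in O$, and $\pi(j)=\mathbf e_\nu-\mathbf e_\mu$ if $j\in\Lambda_\nu-\Lambda_\mu$. The property of sums of three $b_\nu$'s gives
\[ \pi(x-x')+\pi(x'-x'')=\pi(x-x'')\qquad(x,x',x''\in G). \]
Fix $x_0\in G$. Any two of the nonzero vectors $\pi(x-x_0)=\mathbf e_\nu-\mathbf e_\mu$ differ by a value of $\pi$, so they agree in $\nu$ or in $\mu$. It follows that all of them agree in $\nu$, or all agree in $\mu$. Replacing $G$ by $-G$ if necessary, we obtain labels $\nu(x)$ with $\pi(x-x')=\mathbf e_{\nu(x)}-\mathbf e_{\nu(x')}$.

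Points with the same label differ by an element of $O$, and $|O|<m/2$. So at least three labels occur, and at least two of them are outer points. Points with different labels satisfy $x-x'\in\Lambda_{\nu(x)}-\Lambda_{\nu(x')}$. Applied to points with outer labels, this gives a single $\tau$ with $x-\tau\in\Lambda_{\nu(x)}$ for all of them. Comparing any other point with one of these gives the same conclusion for it. This proves the claim.

Since $G$ is free, it uses at most one member of each pair. So $|G|=m$, and $G$ uses every solid site and one member of each pair. The reflected case is excluded, because $G$ would contain a translate of $\{-z_0,-z_1,-z_2\}$. Such a group has diameter $W$, so the next group starts no earlier than $\min G+P=\min G+r|G|$. If instead $|G|<m$, then the next group starts no earlier than $\min G+P-W>\min G+r|G|$, since $r>W$.

Thus the integer intervals $[\min G,\min G+r|G|)$ are disjoint, and their union $Y$ equals $\Z$ only if $X$ is perfect. We have $|Y\cap[0,n)|=r|X\cap[0,n)|+O(P)$. The distribution of $Y$ is also translation invariant, so $\Pr(0\in Y)=r\Pr(0\in X)$. The lemma follows.
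\end{proof}

\begin{lemma}
\label{lem:perfect}
The equation $\E_\theta$ is $(r-1)$-regular. If it is not $r$-regular, then it is avoided by an $r$-coloring of $\Q_+$ in which, for every color class $A$ and almost every $s\in\R$, the set
\[ X(A,s)=\{j\in\Z:\lambda^{s+j}\in C(A)\} \]
is perfect.
\end{lemma}

\begin{proof}
Take an $r$-coloring of $\Q_+$ that avoids $\E_\theta$. The closure of its dilates by powers of $\lambda$, in the product topology, is a compact metrizable space of colorings that avoid $\E_\theta$. By averaging along an orbit and taking a weak limit, we obtain a probability measure on it that is invariant under dilation by $\lambda$. Let $A_1,\ldots,A_r$ be a random coloring with this distribution, and let $s$ be independent of it and uniform in $[0,1)$.

The condition $x\in C(A_c)$ can be stated by quantifying over rationals and rational intervals, so it is Borel in $x$ and the coloring. Also $C(\lambda A)=\lambda C(A)$. Hence $X(A_c,s)$ has a translation invariant distribution. By the Poincar\'e recurrence theorem, almost surely each $C(A_c)$ is empty or has infimum $0$. Lemma \ref{lem:real}(c), applied to each coefficient $\lambda^j$ with $j\in F$, to each pair link, and to the two orientation links together, now shows that $X(A_c,s)$ is almost surely free.

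These $r$ sets cover $\Z$ by (\ref{eq:cover}). So equality holds for each of them in Lemma \ref{lem:free}, and all are almost surely perfect. Fubini's theorem gives the required coloring. If the original coloring used only $r-1$ colors, one of the sets would always be empty, which is impossible.
\end{proof}

So far, the position of the template could depend on $s$ in an arbitrary way. To rule this out we use a simple observation, in which $\alpha=-\infty$ is allowed.
\begin{itemize}
\item[($*$)] Let $Y\subseteq\R$ be closed, and suppose each point of $Y$ greater than $\alpha$ is a limit of smaller points of $Y$. Then $(\alpha,y]\subseteq Y$ for all $y\in Y$.
\end{itemize}
Indeed, if $x\in(\alpha,y)$ were not in $Y$, then the least point of $Y\cap[x,y]$ would violate the hypothesis.

\begin{lemma}
\label{lem:align}
In the coloring of Lemma \ref{lem:perfect}, there are a color class $A$ and a real number $s_0$ such that, for almost every $s\in(s_0,s_0+1)$, the set $X(A,s)$ contains all solid sites and one of $L_{v,i}+tP$ and $R_{v,i}+tP$ for each $v,i,t$.
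\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:sums} to $(1,2)$. We obtain a class $A$, an element $y\in A\cap(1,2)$, and an open interval $J\subseteq U(A)\cap[N,2N]$ of length $4$. Write $C=C(A)$, $U=U(A)$, and $\Gamma=\log_\lambda C$. Since perfect sets are unbounded below, $\inf C=0$, and Lemma \ref{lem:real} applies.

We first find a long gap in $\Gamma$. Put $j_1=P-W-\ell-1$, and consider the numbers $\lambda^jy$ for $W<j\leq j_1$. As $\lambda\leq2$, the greedy algorithm writes every number in $[0,\lambda^{j_1}]$ as a subset sum $\sigma$ of these numbers plus a remainder in $[0,by)\subseteq[0,2b)$. The intervals $\sigma+bJ$ therefore cover $[2Nb,\lambda^{j_1}]$. They are disjoint from $\overline A$ by Lemma \ref{lem:real}(a). Since $r$ is large, it follows that $\Gamma$ is disjoint from $[0.1P,0.9P]$.

Call $s$ {\it typical} if $X(A,s)$ is perfect, and define the compact set
\[ B=\{s\in[0.1P,1.1P]: s\in\Gamma,\ s+W\in\Gamma\}\subseteq[0.9P,1.1P]. \]
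In a perfect set, the only elements at distance $W$ are the two ends of a copy of the template. So if $s$ is typical, then $B$ contains exactly one point of $s+\Z$, and this point marks the start of a copy. Let $Y=B-\{0,1,2,\ldots\}$, which is closed.

Let $s\in B$. Since $U$ is open and has infimum $0$, there are typical $s'\in(s-1,s)$ arbitrarily close to $s$ with $\lambda^{s+W}-\lambda^{s'+W}\in bU$. Let $s'-i$ be the point of $B$ in $s'+\Z$, so that $|i|\leq0.2P+1$. If $i\geq1$, then $W+i\in F$ and
\[ \lambda^{s+W}\in\lambda^{W+i}\cdot\lambda^{s'-i}+bU, \]
contrary to Lemma \ref{lem:real}(a). Hence $i\leq0$, and $s'\in Y$.

Thus every point of $Y$ is a limit of smaller points of $Y$. By ($*$), we have $Y=(-\infty,s_1]$ for some $s_1$. For typical $s$, the point of $B$ in $s+\Z$ is the greatest point of $Y$ in $s+\Z$, so it lies in $(s_1-1,s_1]$. As $\min\Lambda=z_0$, we may take $s_0=s_1-1-z_0$.
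\end{proof}

\paragraph{From the template to a run.}

\begin{lemma}
\label{lem:lower}
If $\E_\theta$ is not $r$-regular, then there is a $\theta$-run.
\end{lemma}

\begin{proof}
Take $A$ and $s_0$ from Lemma \ref{lem:align}, and put $C=\lambda^{-s_0}C(A)$ and $U=\lambda^{-s_0}U(A)$. By homogeneity, Lemma \ref{lem:real}(b) holds for this set $C$, and Lemma \ref{lem:real}(a) holds with $C$ in place of $\overline A$. For a site $p$, let $C_p=[1,\lambda]\cap\lambda^{-p}C$. These sets are closed. So Lemma \ref{lem:align} gives $C_p=[1,\lambda]$ for solid $p$, and $C_L\cup C_R=[1,\lambda]$ for $L=L_v+tP$ and $R=R_v+tP$.

If $x\in C_L$, then the pair link and Lemma \ref{lem:real}(a) show that $x-\lambda^{-L}bu\notin C_R$ for all $u\in U$. So every point of $C_L$ greater than $1$ is a limit of smaller points of $C_L$. Define $y_v(t)=\max(C_L\cup\{1\})$. By ($*$),
\[ (1,y_v(t)]\subseteq C_L\qquad\text{and}\qquad(y_v(t),\lambda]\subseteq C_R. \]
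We check the conditions of the system using Lemma \ref{lem:real}(b), and omit $t$ from the notation.

If $1<y_v<\lambda$, then the intervals $\frac34(y_v,\lambda)$ and $(1,y_v)$ intersect. A link of type (B) forbids this, so the conditions of type (B) hold. If $y_u>\kappa y_v$ with $\kappa\geq1$, then $\kappa(y_v,\lambda)$ and $(1,y_u)$ intersect. So the conditions of type (C) hold. Here the solid site $z_0$ acts as a source with $y_v=1$, or as a target with $y_u=\lambda$. In the same way, the parameter link gives $y_{v_*}\leq\theta$.

In particular, $\frac98\leq y_v\leq\frac{11}8$ for $v\in V_0$. If a condition of type (M) failed, then the average of two numbers slightly above $y_v$ and $y_{v'}$ would lie in $(1,y_u)$, which its two links forbid. So all conditions of the system hold. By Definition \ref{def:system}, for $v\in V_0$,
\begin{equation}
\label{eq:slack}
y_v+y_{\bar v}\geq\tfrac52\qquad\text{and}\qquad y_{\bar v_*}+\theta\geq y_{\bar v_*}+y_{v_*}\geq\tfrac52.
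\end{equation}

It remains to prove equality, and for this we use all terms of $\E_\theta$. Give the variable of the balance link of $v$ the value $\lambda^{L_v+tP}y_v(t)$. Give each other variable on the right side the value $\lambda^{q(j)+1+tP}$, where $j$ is the exponent of its coefficient. These values lie in $C$, by Lemma \ref{lem:exponents}(c). The right side then equals $\lambda^{D+tP}\Sigma(t)$, which by Lemma \ref{lem:real}(b) is not in the interior of $C$. Since $D+tP$ is solid, $\Sigma(t)\notin(1,\lambda)$.

By (\ref{eq:balance}), we have $\Sigma(t)\leq1+\frac45\cdot\frac18+\frac1{10}\cdot\frac14<\lambda$. Hence $\Sigma(t)\leq1$. As $w$ and $\gamma_1$ are positive, (\ref{eq:balance}) now forces equality throughout (\ref{eq:slack}). So the numbers $y_v(t)$ form a $\theta$-run.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\theta=\frac98+\frac1{4k}$. By Lemmas \ref{lem:upper} and \ref{lem:lower} and Corollary \ref{cor:system}, the equation $\E_\theta$ is $r$-regular if and only if $k\in K$. It is $(r-1)$-regular by Lemma \ref{lem:perfect}. One of its coefficients is a fixed rational multiple of $\theta$, and the others do not depend on $k$. So multiplying by a fixed integer puts it in the form (\ref{eq:main}). The number of variables is $|F|+20r+O(1)=O(r)$, and does not depend on $K$.

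Finally, no exponent is zero, and each coefficient with positive exponent exceeds $1$. A negative exponent $j$ has $\delta(j)\leq0$, so by Lemma \ref{lem:exponents}(b) the coefficients with negative exponents add up to at most $1/10$. Thus no set of coefficients on the right side of $\E_\theta$ has sum $1$. By Rado's theorem, $\E_\theta$ is not regular.
\end{proof}

\section{Extensions}
\label{sec:ext}
In this section we fix $r\geq r_0$ and $n$ as in Theorem \ref{thm:main}. Let $E_k$ be the equation (\ref{eq:main}) for a recursively enumerable set $K$ that is not computable, multiplied by $k$ so that its coefficients are integers.

The {\it Rado number} $R_r(E)$ of an $r$-regular equation $E$ is the least $M$ such that every $r$-coloring of $\{1,\ldots,M\}$ contains a monochromatic solution. For several one-parameter families, $R_3$ is a polynomial in the parameter \cite{cdw}. With more colors and variables, no formula of this kind can hold in general, even as an upper bound.

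\begin{theorem}
For every computable function $f:\N\to\N$, there are infinitely many $k$ such that $E_k$ is $r$-regular and $R_r(E_k)>f(k)$.
\end{theorem}

\begin{proof}
Otherwise, for all large $k$, we could decide whether $k\in K$ by examining the $r$-colorings of $\{1,\ldots,f(k)\}$.
\end{proof}

Fox and Radoi\v ci\'c \cite{fr} showed that the degree of regularity of an equation over the reals can depend on the axiom of choice (see also \cite{afg}). Over the positive integers, even ZFC does not always determine it.

\begin{theorem}
If ZFC is consistent, then there is a linear homogeneous equation in $n$ variables whose degree of regularity is $r-1$, but for which ZFC does not prove this.
\end{theorem}

\begin{proof}
Let $K'$ be the set of $k$ for which ZFC proves that $E_k$ is not $r$-regular. This set is recursively enumerable. If $k\in K$, then a finite computation shows that $E_k$ is $r$-regular, and ZFC can verify it. So $K'$ is disjoint from $K$. Since $K$ is not computable, some $k$ lies in neither set, and $E_k$ is the required equation.
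\end{proof}

We also note that Theorem \ref{thm:main} holds, with the same equations, for colorings of $\Q_+$, for colorings of $\R_+$, and for measurable colorings of $\R_+$. Each such coloring restricts to $\N$, and the coloring in Lemma \ref{lem:upper} is a coloring of $\R_+$ by intervals.

\section{Conclusion}
Rado's criteria decide $r$-regularity for $r=2$, and for all $r$ at once. By Theorem \ref{thm:main}, a decidable criterion can exist for only finitely many individual values of $r$. Our constant $r_0$ is effective but very large, and the proof says nothing about small $r$ or about equations in few variables. In particular, we do not know whether the degree of regularity of $ax+by=cz$ is computable. Our construction needs many colors in order to keep the terms of the equation apart, and we expect that three colors leave too little room for any similar encoding.

\begin{conjecture}
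There is an algorithm that decides whether a single linear homogeneous equation with integer coefficients is $3$-regular.
\end{conjecture}

\end{document}
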